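# Exact connection probabilities in planar critical bond percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute exactly the joint law of the connections among any finite set of vertices in critical bond percolation on the infinite square, triangular and hexagonal lattices. It is obtained from one explicit Schur function by finitely many divided differences. On $\mathbb Z^2$ all these probabilities lie in $\mathbb Z[\frac12,\sqrt3]$, and they are dyadic rationals for vertices on a common diagonal. On the triangular and hexagonal lattices they lie in the cubic field $\mathbb Q(p_c)$. In particular, diagonal neighbours in $\mathbb Z^2$ are connected with probability $11/16$, as predicted by a conjecture of Mitra and Nienhuis.

## 1. Introduction

A *finite connectivity event* is a Boolean combination of finitely many events $\{e\text{ is open}\}$ and $\{u\leftrightarrow v\}$. The connecting paths may use the whole infinite lattice.

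**Theorem 1.** Consider critical bond percolation.

- **(a)** On $\mathbb Z^2$, every finite connectivity event has probability in $\mathbb Z[\frac12,\sqrt3]$.
- **(b)** If the event involves only connections among vertices $(k,k)$, its probability lies in $\mathbb Z[\frac12]$.
- **(c)** On the triangular and hexagonal lattices, every finite connectivity event has probability in $\mathbb Q(2\sin\frac{\pi}{18})$.

Theorem 2 computes all these numbers. For example,
$$\mathbb P\big((0,0)\leftrightarrow(1,1)\big)=\frac{11}{16},\qquad
\mathbb P\big((1,0)\leftrightarrow(0,0)\leftrightarrow(0,1)\big)=\frac{108\sqrt3-177}{16}.\tag{1}$$

### 1.1 The exact law

Take a locally finite edge-to-edge tiling of the plane by unit rhombi, with no vertical edge. Orient the edges from left to right, and colour the vertices alternately primal and dual. In each rhombus, independently, open exactly one diagonal. The diagonal joining the two corners of angle $\theta$ is chosen with probability
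$$p(\theta)=\frac{\sin(\theta/3)}{\sin((\pi+\theta)/3)}=1-p(\pi-\theta).$$
The open primal diagonals form isoradial bond percolation [GM]. The square tiling gives $p=\frac12$ on $\mathbb Z^2$. The rhombille tiling gives the critical triangular and hexagonal models, with $p(\pi/3)=2\sin\frac\pi{18}$.

In each rhombus, draw two arcs joining the midpoints of its sides and avoiding the open diagonal. These arcs form the *strands* of the $O(1)$ loop model.

A *lens* is the closed region between two directed paths $\gamma_-,\gamma_+$ with the same endpoints, where $\gamma_-$ lies weakly below $\gamma_+$. The paths may touch. If they coincide, the lens is a *slit*. They have the same number $m$ of edges (see §6). We assume:

- **(H1)** every bounded set lies in a lens;
- **(H2)** almost surely there is no infinite primal or dual cluster.

Both hold for the three lattices of Theorem 1 (see §7).

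Cut the plane along $\gamma_\pm$ and remove the lens. Number the $2m$ boundary edges counterclockwise from the left endpoint. Let $\alpha_j$ be the direction of travel along edge $j$, so that
$$\alpha_1,\dots,\alpha_m\in(-\tfrac\pi2,\tfrac\pi2),\qquad \alpha_{m+1},\dots,\alpha_{2m}\in(\tfrac\pi2,\tfrac{3\pi}2).\tag{2}$$
The strands outside the lens pair these edges. This defines a random element $\Pi$ of the set $\mathrm{NC}_m$ of noncrossing perfect matchings of $\{1,\dots,2m\}$.

Let $\rho$ be the nested matching $j\leftrightarrow 2m+1-j$. The Temperley–Lieb generator $e_i$ pairs $i$ with $i+1$ and joins their former partners. Closed loops are always erased. Put
$$q=e^{2\pi\mathrm i/3},\qquad \eta_j=e^{\mathrm i\alpha_j/3},\qquad
\xi_j=\begin{cases}\eta_j,&j\le m,\\ -q\,\eta_j,&j>m.\end{cases}$$
Write $i\sim j$ if both indices are $\le m$ or both are $>m$. Let $s_\lambda$ be the Schur polynomial of $\lambda=(m,m-1,m-1,\dots,1,1,0)$. Define
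$$W_\rho=(-1)^{\binom m2}\,\frac{s_\lambda(\xi_1,\dots,\xi_{2m})}{\prod_{i\le m<j}(\xi_i+\xi_j)}\;\prod_{i<j,\ i\sim j}\frac{q\xi_i^2-q^{-1}\xi_j^2}{\xi_i^2+\xi_i\xi_j+\xi_j^2}.\tag{3}$$
Let $s_i$ exchange $\eta_i$ and $\eta_{i+1}$, and set
$$T_iF=(q\eta_i^2-q^{-1}\eta_{i+1}^2)\,\frac{s_iF-F}{\eta_{i+1}^2-\eta_i^2}\qquad(1\le i<2m).$$

**Theorem 2.** There is a unique family $(W_\sigma)_{\sigma\in\mathrm{NC}_m}$ of rational functions of $\eta$ that satisfies (3) and
$$T_iW_\sigma=\sum_{\sigma'\ne\sigma,\ e_i\sigma'=\sigma}W_{\sigma'}\qquad\text{whenever }\sigma\text{ pairs }i\text{ with }i+1.\tag{4}$$
The system is triangular: each $W_\sigma$ is an integer combination of products of the $T_i$ applied to $W_\rho$. These functions are regular on the domain (2). For every tiling satisfying (H1) and (H2), and every lens,
$$\mathbb P(\Pi=\sigma)=W_\sigma(\alpha).$$

There is also a finite-size statement.

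**Theorem 3.** Consider the bi-infinite cylinder of square tiles of circumference $2n>m$, slit along $m$ consecutive edges of a circle. For each $\sigma\in\mathrm{NC}_m$, the probability $\mathbb P(\Pi=\sigma)$ is a rational function of $n$.

### 1.2 Previous work

*On the boundary.* Fonseca and Zinn-Justin [FZ] used the polynomial solution of the quantum Knizhnik–Zamolodchikov (qKZ) equation to compute two families of connection probabilities on the boundary of a half-infinite cylinder. Romik [Ro] conjectured that boundary submatching probabilities are rational in the circumference, and dyadic in the half-plane. Akyazi-Zavadski, Berestycki and Chhita [ABC] proved rationality for nested arches. They also report a forthcoming full solution by Romik.

*In the bulk.* Duality gives the nearest-neighbour connection probability $3/4$ on $\mathbb Z^2$. Hu, Blöte, Ziff and Deng [HBZD] derived the nearest-neighbour values on the triangular and hexagonal lattices. They also confirmed by simulation the value $11/16$, which follows from a conjecture of Mitra and Nienhuis [MN].

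*Spin chains.* For the related XXZ chain there are multiple integral formulas for spin correlations [JM, KMT]. At the anisotropy corresponding to percolation, they have been evaluated for special observables [KMST] and for up to six sites [SS], with rational answers. Cantini [Ca] computed the finite-size emptiness formation probability. We do not use these results. However, Lemma 6 is modelled on Cantini's computation, and Proposition 9(b) is the analogue of the exchange relation in [JM]. That the answer depends only on the boundary directions is an instance of Baxter's $Z$-invariance [Ba].

To our knowledge, Theorems 1–3 are new, and even the algebraicity of general bulk connection probabilities had not been proved.

*Method.* We glue two copies of the qKZ solution along a seam of length $N$. Viewed as sequences in $N$, all components of the glued vector lie in a space of dimension $2^{m-1}$, which is spanned by products of two Schur functions (§3). This lets us take $N\to\infty$ (§4). In the limit a new exchange relation appears between the two halves, and it determines all components from one (§5). We then identify the limit with the percolation law (§6) and study its denominators (§7).

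## 2. The half-cylinder ground state

Let $Z(z_1,\dots,z_{2n})=s_{(n-1,n-1,\dots,1,1,0,0)}(z)$, with $Z=1$ for $n=0$. Put
$$D(z_1,\dots,z_k)=\prod_{i<j}(qz_i-q^{-1}z_j),\qquad
R_i(z,w)=1+\frac{w-z}{qz-q^{-1}w}\,(e_i-1).$$
Since $e_i^2=e_i$, we have $R_i(z,w)R_i(w,z)=1$. Also,
$$R_i(z,e^{2\mathrm i\theta/3}z)=1-p(\theta)+p(\theta)\,e_i.\tag{5}$$

We use the following results of Di Francesco and Zinn-Justin ([DZ1, §3]; see also [DZ2, §3.1]). There is a vector $\Psi(z)=\sum_{\sigma\in\mathrm{NC}_n}\Psi_\sigma(z)\,\sigma$ with the properties below. The constants in them correspond to the normalisation in (P1).

- **(P1)** Each $\Psi_\sigma$ is a polynomial of degree at most $n-1$ in each variable, and $\sum_\sigma\Psi_\sigma=Z$. Rotating the variables cyclically rotates the matchings.
- **(P2)** $\Psi(\dots,z_{i+1},z_i,\dots)=R_i(z_i,z_{i+1})\,\Psi(\dots,z_i,z_{i+1},\dots)$.
- **(P3)** If $z_{i+1}=q^{-1}z_i$, then $\Psi$ equals $\prod_{j\ne i,i+1}(z_j-qz_i)$ times the vector $\Psi$ of the remaining variables, with the arch $(i,i+1)$ inserted.
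- **(P4)** The nested component is $(-1)^{\binom n2}D(z_1,\dots,z_n)D(z_{n+1},\dots,z_{2n})$.
- **(P5)** If $z_j=e^{2\mathrm i\varphi_j/3}$ with all $\varphi_j\in(-\frac\pi2,\frac\pi2)$, then $\Psi$ is $Z$ times a probability vector. At $z=(1,\dots,1)$ this vector is the law of the boundary matching of the half-infinite cylinder.

Summing (P3) gives
$$Z(z,q^{-1}z,z_3,\dots,z_{2n})=\prod_{j\ge3}(z_j-qz)\;Z(z_3,\dots,z_{2n}).\tag{6}$$
In particular, $Z$ vanishes when three of its arguments are $z,qz,q^{-1}z$.

The value $Z_n=Z(1^{2n})$ equals $3^{\binom n2}\prod_{i=0}^{n-1}\frac{(3i+1)!}{(n+i)!}$ [DZ1, §2]. Hence
$$\frac{Z_{n+1}Z_{n-1}}{Z_n^2}=\frac{9(9n^2-1)}{4(4n^2-1)}.\tag{7}$$

## 3. Gluing two half-cylinders

Fix $m\ge1$ and variables $x=(x_1,\dots,x_{2m})$. Let $r\in\{m,m+1\}$ and $N\equiv r\pmod2$. Take the two vectors
$$\Psi(x_1,\dots,x_r,y_1,\dots,y_N),\qquad \Psi(y_N,\dots,y_1,x_{r+1},\dots,x_{2m}),$$
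and, for each $j$, join the two points labelled $y_j$. Extending this operation bilinearly gives a vector $\Omega^r_N(x;y)$ indexed by $\mathrm{NC}_m$.

For $S\subseteq\{1,\dots,2m\}$ with $|S|\equiv r\pmod 2$, put
$$P^S_N=Z(x_S,y)\,Z(x_{S^c},y).$$
The components of $\Omega^r_N$ sum to $P_N^{[r]}$, where $[r]=\{1,\dots,r\}$.

Let $K=\mathbb C(x)$. Let $\mathcal F$ be the $K$-vector space of sequences $(F_N)_{N\ge0,\ N\equiv r\ (2)}$ with the following two properties. First, $F_N$ is a symmetric polynomial in $y_1,\dots,y_N$ over $K$, of degree at most $N+m-2$ in each variable. Second, for $N\ge2$,
$$F_N\big|_{y_2=q^{-1}y_1}=\prod_{i=1}^{2m}(x_i-qy_1)\prod_{j=3}^N(y_j-qy_1)^2\;F_{N-2}(y_3,\dots,y_N).\tag{8}$$
By (6), each sequence $P^S$ belongs to $\mathcal F$.

**Lemma 4.** Every component of $(\Omega^r_N)_N$ belongs to $\mathcal F$.

*Proof.* The degree bound follows from (P1).

Exchanging $y_j$ and $y_{j+1}$ applies $R(y_j,y_{j+1})$ to the first vector and $R(y_{j+1},y_j)$ to the second. A generator $e$ can be slid across the seam, so these two operators cancel. This proves symmetry.

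Now set $y_2=q^{-1}y_1$ and apply (P3) to the first vector. The new arch caps the points $y_2,y_1$ of the second vector. Capping after $e$ is the same as capping, so capping after $R$ is also the same as capping. By (P2), the capped second vector is therefore symmetric in $y_1,y_2$. We may exchange these two variables and apply (P3) again. The two scalar factors multiply to the one in (8). ∎

**Lemma 5.** The space $\mathcal F$ has dimension $2^{m-1}$ and is spanned by the sequences $P^S$. An element of $\mathcal F$ is determined by its terms with $N\le m$.

*Proof.* Let $F_N$ be the first nonzero term of an element of $\mathcal F$. By (8) and symmetry, it is divisible by $\prod_{i<j}(y_i^2+y_iy_j+y_j^2)$. The quotient is symmetric, of degree at most $m-N$ in each variable. Thus $N\le m$, and the possible quotients lie in a space of dimension $\binom mN$. Consequently
$$\dim\mathcal F\le\sum_{N\equiv r\ (2)}\binom mN=2^{m-1}.$$

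Let $T,U$ range over the $2^{m-1}$ subsets of $[m]$ whose size has the parity of $r$. Consider the matrix
$$M_{T,U}=P^T_{|U|}\big|_{y=(qx_i)_{i\in U}}.$$
Its entries are polynomials in $x$. Specialise $x_{m+i}=q^{-1}x_i$ for $1\le i\le m$.

If some $i$ lies in $U\setminus T$, then the factor $Z(x_{T^c},y)$ has the arguments $x_i,q^{-1}x_i,qx_i$, and vanishes. If $U=T$, then the arguments of each factor split into pairs of ratio $q^{\pm1}$, with different pairs involving different variables $x_i$. Both factors are then nonzero by (6).

The specialised matrix is thus triangular with nonzero diagonal. Hence $\det M\neq0$, and the $2^{m-1}$ sequences $P^T$ are independent. ∎

**Lemma 6.** For $r=m$, the nested component is
$$\Omega^m_{N,\rho}=D(x_1,\dots,x_m)\,D(x_{m+1},\dots,x_{2m})\;\Sigma_N,\qquad
\Sigma_N=\sum_{|S|=m}\frac{P^S_N\,\prod_{i\in S}x_i}{\prod_{i\in S,\,j\notin S}(x_i-x_j)}.$$

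*Proof.* Both sides belong to $\mathcal F$, so it suffices to consider $N\le m$.

The matching $\rho$ needs $m$ strands to cross the seam. So the left side vanishes for $N<m$. For $N=m$, both glued matchings must be nested. By (P4), the left side is then the product of the two displayed factors $D$ with
$$D(y_1,\dots,y_m)D(y_m,\dots,y_1)=(-1)^{\binom m2}\prod_{i<j}(y_i^2+y_iy_j+y_j^2).\tag{9}$$

The function $\Sigma_N$ is symmetric in $x$ and has at most simple poles on the hyperplanes $x_i=x_j$. It is therefore a polynomial. Its degree in each $x_i$ is at most $(N-m)/2$. So it vanishes for $N<m$, and $\Sigma_m$ does not depend on $x$.

To evaluate $\Sigma_m$, set $x_i=qy_i$ and $x_{m+i}=q^{-1}y_i$. Only the sets $S$ containing exactly one of $i,m+i$ for every $i$ contribute. For such a set, write $x_S=(q^{\epsilon_i}y_i)_i$ with $\epsilon_i=\pm1$. By (6),
$$Z(x_S,y)=\prod_{i<j}(y_j-q^{-\epsilon_i}y_i)(q^{\epsilon_j}y_j-q^{-\epsilon_i}y_i).$$
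The factor $Z(x_{S^c},y)$ is obtained by replacing $\epsilon$ with $-\epsilon$. After cancellation, the term of $S$ equals (9) multiplied by $\prod_i q^{\epsilon_i}/(q^{\epsilon_i}-q^{-\epsilon_i})$. These products sum to $1$. ∎

## 4. The infinite-volume limit

Let $\mathcal S=\{\varphi\in\mathbb C:|\operatorname{Re}\varphi|<\pi\}$ and
$$g(\varphi)=\frac{2\sin(\varphi/2)}{3\sin(\varphi/3)}.$$
The function $g$ is holomorphic and nonzero for $|\operatorname{Re}\varphi|<2\pi$, and $g(0)=1$.

We use a standard *division principle*. Suppose that $\Delta\not\equiv0$ and $F_n$ are holomorphic on a domain, and that $\Delta F_n$ converges locally uniformly. Then so does $F_n$. To see this, apply the maximum principle on small parallel complex discs whose boundaries avoid the zeros of $\Delta$.

The next lemma follows the method of Gorin and Panova [GP]. We give a proof because we need the whole strip $\mathcal S$.

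**Lemma 7.** Fix $k$ and put $M=2n-k$. As $n\to\infty$, locally uniformly on $\mathcal S^k$,
$$\frac{Z(e^{2\mathrm i\varphi_1/3},\dots,e^{2\mathrm i\varphi_k/3},1^M)}{Z_n}
=(1+o(1))\prod_{j}e^{\mathrm i(n-1)\varphi_j/3}g(\varphi_j)^M\prod_{i<j}g(\varphi_i-\varphi_j).$$

*Proof.* Let $E$ be the span of the $2n$ functions $e^{\mathrm i(l\pm1/3)\varphi}$, where $l=1-n,3-n,\dots,n-1$. Write $z_j=e^{2\mathrm i\varphi_j/3}$. By the bialternant formula, $Z(z)\prod_je^{-\mathrm i(n-1)\varphi_j/3}$ is a constant times the alternant of any basis of $E$, divided by $\prod_{i<j}\sin\frac{\varphi_i-\varphi_j}3$.

Put
$$f(\varphi)=\int_{-\varphi}^{\varphi}(\cos\beta-\cos\varphi)^{n-1}e^{\mathrm i\beta/3}\,d\beta.$$
Expanding the integrand shows that $f\in E$. The substitution $\sin(\beta/2)=u\sin(\varphi/2)$ gives
$$f(\varphi)=c_n\sin^{2n-1}(\varphi/2)\,h_n(\varphi),\qquad
h_n(\varphi)=\int_0^1\frac{\cos(\beta/3)}{\cos(\beta/2)}\,d\nu_n(u).\tag{10}$$
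Here $c_n>0$, and $\nu_n$ is the probability measure proportional to $(1-u^2)^{n-1}du$.

The map $\varphi\mapsto\sin(\varphi/2)$ sends $\mathcal S$ conformally onto the star-shaped domain $\mathbb C\setminus((-\infty,-1]\cup[1,\infty))$. Hence (10) holds on all of $\mathcal S$. Since $\nu_n$ concentrates at $0$, we have $h_n\to1$ locally uniformly.

For $0\le l<2n$, the derivative $f^{(l)}\in E$ vanishes at $0$ to order exactly $2n-1-l$. These derivatives therefore form a basis of $E$. Use this basis and send $M$ of the angles to $0$. The confluent alternant is block triangular. It follows that the left side of the lemma, divided by $\prod_je^{\mathrm i(n-1)\varphi_j/3}g(\varphi_j)^M$, is a constant multiple of
$$\det\left(\frac{f^{(l)}(\varphi_j)}{c_n\,n^l\sin^M(\varphi_j/2)}\right)_{0\le l<k,\ 1\le j\le k}\Big/\ \prod_{i<j}\sin\frac{\varphi_i-\varphi_j}3.\tag{11}$$
By (10) and the Leibniz rule, the entries converge locally uniformly to $\sin^{k-1-l}(\varphi_j/2)\cos^l(\varphi_j/2)$. The determinant of these limits is $\pm\prod_{i<j}\sin\frac{\varphi_i-\varphi_j}2$.

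By the division principle, (11) converges to a nonzero multiple of $\prod_{i<j}g(\varphi_i-\varphi_j)$. Evaluating at $\varphi=0$ fixes the constant. ∎

**Proposition 8.** Put $\xi_j=e^{\mathrm i\varphi_j/3}$, $x_j=\xi_j^2$ and $y=(e^{2\mathrm i\beta/3},1^{N-1})$. As $N\to\infty$, the vector $\Omega^r_N/P^{[r]}_N$ converges locally uniformly for $(\varphi,\beta)\in\mathcal S^{2m+1}$. Its limit $V^r(\varphi)$ is holomorphic, is rational in $\xi$, and **does not depend on $\beta$**. The component $V^m_\rho$ equals the right side of (3).

*Proof.* Put
$$G(S)=\prod_{i<j,\ i,j\in S}\frac{\xi_i^3-\xi_j^3}{\xi_i^2-\xi_j^2}.$$
Apply Lemma 7 to both factors of $P^S_N$, with $M=N-1$, and use
$$g(\varphi_i-\varphi_j)=\frac23\,e^{-\mathrm i(\varphi_i+\varphi_j)/6}\,\frac{\xi_i^3-\xi_j^3}{\xi_i^2-\xi_j^2}.$$
The product of the factors involving $\beta$ is the same for all $S$. So are the powers $g(\varphi_j)^{N-1}$ and the remaining exponential factors. By (7), the ratios of the constants converge. Therefore
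$$\frac{P^S_N}{P^{[r]}_N}\longrightarrow\kappa_{|S|}\,\frac{G(S)G(S^c)}{G([r])G([r]^c)},\tag{12}$$
with constants $\kappa_{|S|}$ and $\kappa_r=1$. Moreover, on any given compact set, $P_N^{[r]}$ has no zero once $N$ is large.

By Lemmas 4 and 5, there are polynomials $\Delta\ne0$ and $C_{\sigma,S}$, *independent of $N$ and $y$*, such that
$$\Delta(x)\,\Omega^r_{N,\sigma}=\sum_S C_{\sigma,S}(x)\,P^S_N.\tag{13}$$
Now (12) and the division principle give every assertion except the last.

For the last assertion, insert (12) in Lemma 6. Laplace expansion of the determinant with columns $\xi^{3l},\xi^{3l+2}$, for $0\le l<m$, gives
$$\sum_{|S|=m}\frac{G(S)G(S^c)\prod_{i\in S}\xi_i^2}{\prod_{i\in S,\,j\notin S}(\xi_i^2-\xi_j^2)}
=\pm\frac{\det(\xi_j^{3l},\xi_j^{3l+2})}{\prod_{i<j}(\xi_i^2-\xi_j^2)}
=\pm\frac{s_\lambda(\xi)}{\prod_{i<j}(\xi_i+\xi_j)}.$$
This yields (3) up to a global sign. The sign is fixed by $V^m_\rho(0)\ge0$, which follows from (P5). ∎

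## 5. The exchange relation between the two halves

Define
$$W(\alpha)=V^m(\alpha_1,\dots,\alpha_m,\ \alpha_{m+1}-\pi,\dots,\alpha_{2m}-\pi).$$
Since $e^{-\mathrm i\pi/3}=-q$, the variables $\xi$ agree with those of §1.1. Thus $W$ is rational in $\eta$, is regular on (2), and satisfies (3).

**Proposition 9.**

- **(a)** On the domain (2), $W$ is a probability vector.
- **(b)** For every $1\le i<2m$, we have $s_iW=R_i(\eta_i^2,\eta_{i+1}^2)\,W$.
- **(c)** Let $m\ge2$ and let $\alpha$ lie in (2). If $\alpha_{m+1}=\alpha_m+\pi$, then capping the points $m,m+1$ gives the vector $W$ of the remaining $2m-2$ angles. The same holds for the points $1,2m$ if $\alpha_{2m}=\alpha_1+\pi$.

*Proof.* (a) By (P5), $W$ is a limit of probability vectors.

(b) For $i\ne m$, this follows from (P2). For $i=m$, consider $\Omega^{m+1}_N$ with $0<\operatorname{Re}\varphi_{m+1}<\pi$. Choose $\beta=\varphi_{m+1}-\pi$, so that $y_1=q^{-1}x_{m+1}$.

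By (P3), the first half now joins the point $m+1$ to $y_1$. This transfers the point $m+1$ to the second half. Hence $\Omega^{m+1}_N$ is a scalar multiple of
$$\Omega^m_{N-1}(x_1,\dots,x_m,\ q^{-1}x_{m+1},\ x_{m+2},\dots,x_{2m};\,1^{N-1}).$$
Divide each vector by the sum of its components and let $N\to\infty$. Since the limit does not depend on $\beta$, we obtain
$$W(\alpha)=V^{m+1}(\alpha_1,\dots,\alpha_{m+1},\ \alpha_{m+2}-\pi,\dots,\alpha_{2m}-\pi).$$
This holds on an open set, so it is an identity of rational functions of $\eta$. In $V^{m+1}$ the points $m$ and $m+1$ belong to the same half. Thus (P2) gives the relation for $i=m$.

(c) In the first case $x_{m+1}=x_m$. Capping $\Omega^m_N(x;1^N)$ gives the glued vector for $2m-2$ points with seam variables $(x_m,1^N)$. In the second case, rotation covariance gives the glued vector with seam variables $(1^N,x_1)$. The order of the seam variables is irrelevant by Lemma 4. The extra variable does not affect the limit, by Proposition 8. ∎

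Part (b) can be rewritten as $T_iW=(e_i-1)W$, which gives (4).

We now check that (4) is triangular. Encode matchings by parentheses, and let $\ell(\sigma)$ be the sum of the positions of the opening parentheses. Any $\sigma'\ne\rho$ contains ")(" at some positions $i,i+1$. The matching $\sigma=e_i\sigma'$ is obtained by changing these letters to "()", so $\ell(\sigma)=\ell(\sigma')-1$.

Every $\sigma''\notin\{\sigma,\sigma'\}$ with $e_i\sigma''=\sigma$ has "((" or "))" at these positions. It is obtained from $\sigma$ by moving one opening parenthesis to the left, so $\ell(\sigma'')<\ell(\sigma)$. Therefore
$$W_{\sigma'}=T_iW_\sigma-\sum_{\sigma''}W_{\sigma''}\tag{14}$$
determines all components from $W_\rho$, by induction on $\ell$.

## 6. Identification with percolation

To finish the proof of Theorem 2, we show that $W(\alpha)$ is the law of $\Pi$.

**Flips.** Suppose that $\gamma$ and $\gamma'$ are distinct directed paths with the same endpoints, and that $\gamma$ lies weakly below $\gamma'$. We claim that some rhombus between them has both of its lower sides on $\gamma$.

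Take a maximal stretch on which the two paths are apart. Each edge of $\gamma$ in this stretch is the first or the second lower side of the rhombus above it. The initial edge is a first side, and the final edge is a second side. So some first side is immediately followed by a second side. These two edges belong to the same rhombus, because only one rhombus contains the upward direction at their common vertex. This proves the claim.

Thus $\gamma$ can be moved to $\gamma'$ by flipping across one rhombus at a time. In particular, the two paths have the same length.

**Shrinking a lens.** Flip the lower or upper path of a lens inwards. This exchanges two consecutive directions $\alpha_i<\alpha_{i+1}$ and adds one rhombus to the outside. The arcs of this rhombus act on the outside matching as $e_i$ with probability $p(\alpha_{i+1}-\alpha_i)$, and as the identity otherwise. By (5) and Proposition 9(b), this random operation sends the vector $W$ of the old lens to that of the new lens.

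If the two paths share their first or last edge, we may close the cut along that edge. By Proposition 9(c), this operation also sends the old vector $W$ to the new one.

**Coupling.** Let a lens $\Lambda$, with paths $\gamma_\pm$, lie in the interior of a lens $\Lambda'$. Every vertex has an outgoing edge. From the right endpoint of $\Lambda$, follow outgoing edges until the boundary of $\Lambda'$ is reached, and then follow that boundary. This gives a directed path $\delta_R$ to the right endpoint of $\Lambda'$. In the same way we get a directed path $\delta_L$ between the left endpoints.

By flips, move the two paths of $\Lambda'$ to $\delta_L\gamma_-\delta_R$ and $\delta_L\gamma_+\delta_R$. Then close the cuts along $\delta_L$ and $\delta_R$. It follows that the vector $W$ of $\Lambda$ is the law of the matching obtained as follows:

1. Sample a matching outside $\Lambda'$ from the *probability* vector $W$ of $\Lambda'$.
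2. Independently, sample percolation on the rhombi between $\Lambda$ and $\Lambda'$.
3. Read off the resulting matching on the boundary of $\Lambda$.

In step 2, use the restriction of the full-plane percolation. The result then equals $\Pi$ unless a strand from $\Lambda$ reaches the boundary of $\Lambda'$.

By (H2), all strands are almost surely finite. By (H1), we can choose $\Lambda'$ to contain any given disc. So the probability of disagreement can be made arbitrarily small. This proves Theorem 2. ∎

## 7. Arithmetic: proof of Theorem 1

Hypothesis (H2) is classical for the three lattices; see [GM].

For (H1), turn the square tiling by $\pi/4$. Every rectangle of tiles is then a lens. Place the rhombille tiling with edge directions $0,\pm\pi/3$. From a vertex of degree six, the two directed paths with directions $(0,\pi/3)$ and $(0,-\pi/3)$ realise independent periods. Repeat each $k$ times and concatenate the results in both orders. The lenses so obtained contain arbitrarily large discs.

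Two primal corners of a lens are joined by an open path in the cut plane exactly when no arch of $\Pi$ separates them. Indeed, open paths cannot cross strands, and an open primal path runs along one side of every strand. So $\Pi$ and the states of the rhombi inside the lens determine all connections among its vertices. These states are independent of $\Pi$, and their probabilities lie in $\mathbb Z[p_c]$. It therefore suffices to study the numbers $W_\sigma(\alpha)$.

By (3) and (14), $W_\sigma$ belongs to $\mathbb Q(q)(\eta)$ and is homogeneous of degree zero. In particular, we may add a common constant to all the angles.

**Part (c).** For the rhombille tiling, each $\eta_j$ is a power of $e^{\mathrm i\pi/9}$. Thus $W_\sigma(\alpha)$ lies in the real subfield of $\mathbb Q(e^{\mathrm i\pi/9})$. This subfield is $\mathbb Q(2\sin\frac\pi{18})$.

**Parts (a) and (b).** Take an $A\times B$ rectangle of square tiles, so that $m=A+B$. We allow $B=0$, which is a straight slit. Put $\zeta=e^{\mathrm i\pi/6}$, so that $q=\zeta^4$. After a rotation, $\eta_j=\zeta^{d^0_j}$, where
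$$d^0=(0^A,1^B,2^A,3^B).$$
The main task is to exclude the prime $3$ from the denominators.

Let $\mathcal R=\mathbb Z[\zeta,\frac12]$. The element $\sqrt3$ is prime in $\mathcal R$. The element $1-\zeta^k$ is a unit if $4\nmid k$, and is a unit times $\sqrt3$ if $k\equiv\pm4\pmod{12}$.

Call a rational function of $\eta$ *integral* if, for every rearrangement $d$ of $d^0$, the substitution
$$\eta_j=\zeta^{d_j}(1+\sqrt3\,\varepsilon_j)$$
turns it into an element of $\mathcal R[[\varepsilon_1,\dots,\varepsilon_{2m}]]$.

**Lemma 10.** If $F$ is integral, so is $T_iF$.

*Proof.* Clearly $s_iF$ is integral. Fix $d$. If $d_i-d_{i+1}$ is odd, then $\eta_{i+1}^2-\eta_i^2$ is a unit of $\mathcal R[[\varepsilon]]$, and we are done.

Otherwise $q\eta_i^2-q^{-1}\eta_{i+1}^2$ is divisible by $\sqrt3$. If $d_i-d_{i+1}=\pm2$, then $\eta_{i+1}^2-\eta_i^2$ is $\sqrt3$ times a unit. If $d_i=d_{i+1}$, it is $\sqrt3(\varepsilon_{i+1}-\varepsilon_i)$ times a unit, and $s_iF-F$ is divisible by $\varepsilon_{i+1}-\varepsilon_i$. ∎

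**Lemma 11.** The function $W_\rho$ is integral.

*Proof.* Cancelling common factors in (3) shows that, up to a root of unity,
$$W_\rho=\frac{s_\lambda(\xi)\prod_{i<j,\ i\sim j}(\eta_j+q\eta_i)}{\prod_{i<j}(\eta_j-q^{-1}\eta_i)}.\tag{15}$$
Fix $d$. For a polynomial in $\mathcal R[\varepsilon]$, let $v$ be the exponent of the largest power of $\sqrt3$ dividing it. Since $\sqrt3$ is prime, $v$ is additive on products.

A factor of the denominator is a unit if $d_i\ne d_j$, and is $\sqrt3$ times a unit if $d_i=d_j$. So we must show that the numerator has
$$v\ge A(A-1)+B(B-1).\tag{16}$$
A factor $\eta_j+q\eta_i$ has $v\ge1$ whenever $d_i-d_j=\pm2$.

To treat $s_\lambda$, divide the indices into four classes $c=0,1,2,3$, according to the congruence $\xi_j\equiv\zeta^c\pmod{\sqrt3}$. The class of $j$ is $d_j$ for $j\le m$, and $d_j-2$ modulo $4$ for $j>m$. Let $n_c$ be the size of class $c$. The Vandermonde determinant of $\xi$ has $v=\sum_c\binom{n_c}2$.

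Expand $\det(\xi_j^{3l},\xi_j^{3l+2})$ by Laplace's rule along the four classes of rows. Within class $c$, the columns have the same $\mathcal R$-span as
$$(\xi^3-\zeta^{3c})^l,\qquad(\xi^2-\zeta^{2c})(\xi^3-\zeta^{3c})^l\qquad(0\le l<m).$$
In this class $\xi_j^3\equiv\zeta^{3c}\pmod{3\sqrt3}$. So the new columns have valuations at least $0,1,3,4,6,7,\dots$. Every maximal minor of these rows therefore has $v\ge\sum_{t=0}^{n_c-1}\lfloor3t/2\rfloor$. Dividing by the Vandermonde determinant gives
$$v(s_\lambda)\ge\sum_c\sum_{t=0}^{n_c-1}\lfloor t/2\rfloor\ge\sum_c\frac{n_c(n_c-2)}4.$$

Let $a$ and $b$ count the indices $j\le m$ with $d_j=0$ and $d_j=2$, respectively. Then $n_0=A+a-b$ and $n_2=A-a+b$. The indices with even $d_j$ thus contribute at least
$$\frac{n_0(n_0-2)+n_2(n_2-2)}4+ab+(A-a)(A-b)=A(A-1)+\frac{(A-a-b)^2}2$$
to the valuation of the numerator. In the same way, the indices with odd $d_j$ contribute at least $B(B-1)$. This proves (16). ∎

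By (14) and the two lemmas, every $W_\sigma$ is integral. Taking $d=d^0$ and $\varepsilon=0$ gives
$$W_\sigma(\alpha)\in\mathcal R\cap\mathbb R=\mathbb Z[\tfrac12,\sqrt3].$$
This proves (a).

Finitely many vertices on a diagonal of $\mathbb Z^2$ lie on a straight slit, for which $B=0$. Then every $\eta_j$ lies in $\{1,\zeta^2\}\subset\mathbb Q(q)$. Hence $W_\sigma(\alpha)\in\mathbb Q(q)\cap\mathbb Z[\frac12,\sqrt3]=\mathbb Z[\frac12]$. This proves (b). ∎

## 8. The cylinder: proof of Theorem 3

Put $N=2n-m$. By (P5), the probability in question is $\Omega^m_{N,\sigma}(1^{2m};1^N)/Z_n^2$.

The integrand defining $h_n$ in (10) is even in $u$, and
$$\int u^{2l}\,d\nu_n=\prod_{t=0}^{l-1}\frac{2t+1}{2n+2t+1}.$$
So every Taylor coefficient of $h_n$ at $0$ is rational in $n$. By (11), the same is true of the left side of Lemma 7. Together with (7), this shows that every Taylor coefficient of $P^S_N(x;1^N)/Z_n^2$ at $x=1^{2m}$ is rational in $n$.

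Divide (13) by $Z_n^2$, and restrict it to a line through $1^{2m}$ on which $\Delta$ is not identically zero. Compare coefficients at the order of vanishing of $\Delta$. This expresses the probability as a linear combination of those Taylor coefficients, with weights independent of $n$. ∎

## 9. Examples

**Diagonal neighbours.** Take a straight slit with $m=2$ and primal endpoints. The endpoints are connected exactly when $\Pi\ne\rho$. Here $\xi=(1,1,1,1)$ and $s_{(2,1,1,0)}(1^4)=15$. Formula (3) gives $W_\rho=5/16$, which proves the first value in (1).

**Three vertices.** Take the $2\times1$ rectangle containing the edges $oa$ and $ob$, where $o=(0,0)$, $a=(1,0)$ and $b=(0,1)$. Here $\xi=(1,1,\zeta,1,1,\zeta)$, and
$$s_{(3,2,2,1,1,0)}(1,1,1,1,z,z)=6z(5+22z+36z^2+22z^3+5z^4).$$
Formula (3) gives $w:=W_\rho=(281-162\sqrt3)/4$. This is the probability that, outside the rectangle, $o$ is joined to $a$ but not to $b$. By symmetry the same holds with $a$ and $b$ exchanged.

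By duality, the outside events "all three are joined" and "no two are joined" have a common probability $u$. Let $t$ be the probability that only $a$ and $b$ are joined outside. Then
$$2u+2w+t=1,\qquad \tfrac54u+w+t=\mathbb P(a\leftrightarrow b)=\tfrac{11}{16}.$$
Hence $t=47-27\sqrt3$. The probability that all three vertices are connected in $\mathbb Z^2$ is $\frac{11}{16}-\frac t4$, which is the second value in (1). In particular, $\sqrt3$ cannot be removed from Theorem 1(a).

**A check against known values.** For a single rhombus with angle $\theta$ at its primal corners, (3) gives
$$W_\rho=\frac{7+8\cos\frac\theta3}{8+8\cos\frac\theta3}\cdot\frac{1+\cos\frac{2\pi-\theta}3}{1-\cos\frac{2\pi+\theta}3}.$$
The two primal corners are connected with probability $1-(1-p(\theta))W_\rho$. For $\theta=\pi/2$, $\pi/3$ and $2\pi/3$, this is $3/4$, approximately $0.71427$, and approximately $0.80474$. These agree with the square, triangular and hexagonal values of [HBZD].
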